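# A truly subquadratic 5/3-approximation of the girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $O(n^{1.953})$-time algorithm that finds a cycle of length at most $5g/3$ in an unweighted undirected graph of girth $g$. This answers the question of whether a factor below 2 is achievable in truly subquadratic time. More generally, we improve the time–length tradeoff of Roditty and Trabelsi by a polynomial factor for every fixed odd girth and every larger odd target length. We also make their main tradeoff deterministic and remove its restriction to polylogarithmic girth.

## 1. Introduction

Graphs are simple, undirected, unweighted, and given by adjacency lists. The input has $n$ vertices and finite girth $g$. A $C_{\le \ell}$ is a cycle of length at most $\ell$. "Whp" means with probability at least $1-n^{-C}$, for any desired constant $C$.

### Previous results

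Itai and Rodeh [IR] find a cycle of length at most $2\lceil g/2\rceil$ in $O(n^2)$ time. Roditty and Vassilevska Williams [RV] give a 2-approximation in $\tilde O(n^{5/3})$ time.

The best known general tradeoff is the main theorem of Roditty and Trabelsi [RT], which extends [DKS1, KRSVZ]. For real $\gamma\ge1$ (their $\ell-\varepsilon$) and $g=\operatorname{polylog}n$, their randomized algorithm finds a cycle of length at most
$$2\big\lceil \gamma\lceil g/2\rceil\big\rceil\qquad\text{in time }\tilde O(\gamma\, n^{1+1/\gamma}).\tag{1}$$
Thus, for fixed integers with $g\le2\alpha\le2k$, a $C_{\le2k}$ can be found in time $\tilde O(n^{1+\alpha/k})$. Allowing length $2k+1$ gives no gain in (1).

The corresponding multiplicative guarantee is a $2k/3$-approximation in time $\tilde O(n^{1+2/k})$. Kadria, Roditty and Vassilevska Williams [KRV] record this as the state of the art and extend it to weighted graphs. Kadria [K] derandomizes that extension.

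For any factor below 2, these algorithms take quadratic time. Whether a $(2-\varepsilon)$-approximation is possible in truly subquadratic time was raised in [RV], as noted in [DKS2], and is called the main open question in [DKS1].

### New results

**Theorem 1.** For every fixed integer $k\ge2$, a cycle of length at most $\frac{2k+1}{3}g$ can be found whp in time
$$n^{1+\frac2k-\frac{4}{k(19k+4)}+o(1)}.$$
In particular, a $5/3$-approximation takes time $n^{2-1/21+o(1)}$.

| Factor | Previous time | Theorem 1 |
|---|---|---|
| $5/3$ | $O(n^2)$ | $O(n^{1.953})$ |
| $7/3$ | $\tilde O(n^{5/3})$ | $O(n^{1.645})$ |
| $3$ | $\tilde O(n^{3/2})$ | $O(n^{1.488})$ |

Theorem 1 follows from two improvements of (1).

**Theorem 2.** Fix integers $2\le\alpha\le k$. If $g\le2\alpha-1$, a $C_{\le2k+1}$ can be found whp in time $n^{1+\alpha/k-\delta+o(1)}$, where
$$\delta=\frac{4}{k(19k+4)}\quad\text{if }\alpha=2,\qquad \delta=\frac1{7\alpha^2k^3}\quad\text{if }\alpha\ge3.$$

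For example, $k=\alpha$ gives a cycle of length at most $g+2$ in truly subquadratic time for every fixed odd $g$. In truly subquadratic time, (1) gives only $g+3$.

**Theorem 3.** For every real $\gamma\ge1$ and every girth $g$, a cycle of length at most $2\lceil\gamma\lceil g/2\rceil\rceil$ can be found deterministically in time $O(n^{1+1/\gamma}\log^2n)$.

Theorems 1 and 2 use fast matrix multiplication, while Theorem 3 is combinatorial. We do not improve the exponent in (1) when the girth or the target length is even.

### The idea

A shortest cycle of length $2\alpha-1$ through a vertex $a$ gives an edge between two vertices at distance $\alpha-1$ from $a$. We can afford to list that BFS level for every $a$, but not to scan all edges incident to it.

We embed the vertices in low dimension using a polynomial in a normalized adjacency matrix. If the radius-$k$ ball around $a$ induces a tree, there is a linear functional that is large on almost all of level $\alpha-1$ and small on almost all of level $\alpha$. An edge that stays inside level $\alpha-1$ therefore produces an unusually large inner product. Such products can be found without examining all pairs.

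The final step adapts sketching and correlation-search ideas from [CCF, P, V]. The functional is found by the perceptron argument [N]. The use of odd cycles was motivated by removal lemmas relating triangles to 5-cycles [CFSZ, GSW], although we use no result from those papers. Section 3 builds on the ball growing of [KRSVZ] and the remainder handling of [RT].

## 2. Preliminaries

We use a word RAM with $O(\log n)$-bit words and assume $n$ is large. Throughout,
$$d=n^{1/k},$$
where $n$ is the original number of vertices, even after deletions. Let $B(v,i)$ and $V_i(v)$ be the sets of vertices at distance at most $i$ and exactly $i$ from $v$.

We use two published results.

**(JL)** [A] Fix $n^{O(1)}$ vectors and $0<\epsilon\le1/2$. Let $\Pi$ have $r=\Theta(\epsilon^{-2}\log n)$ rows and independent uniform entries $\pm r^{-1/2}$. Whp, all pairs $y,z$ of the vectors, including $y=z$, satisfy
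$$|\langle\Pi y,\Pi z\rangle-\langle y,z\rangle|\le\epsilon\|y\|\|z\|.$$

**(MM)** [VXXZ] If $r\le h^{0.32}$, an $h\times r$ matrix and an $r\times h$ matrix can be multiplied in $h^{2+o(1)}$ operations.

**Truncated BFS.** Run BFS from $v$, scan adjacency lists only at depths less than $i$, and stop at the first non-tree edge. In time $O(|B(v,i)|)$, this finds a $C_{\le2i}$ or returns $B(v,i)$.

In the second case, for $1\le\alpha\le i$, no vertex of $B(v,i-\alpha)$ lies on a $C_{\le2\alpha}$. Indeed, every edge of such a cycle would have been scanned and would be a tree edge. These vertices and their edges can be deleted within the same time bound.

**Tree-like vertices.** Call $v$ *tree-like* if $B(v,k)$ induces a tree. In time linear in the size of the graph, BFS either confirms this or finds a $C_{\le2k+1}$.

**Lemma 4** (standard). In $O(nd)$ time one can find a $C_{\le2k}$, or certify that the graph has fewer than $2nd$ edges and that every nonempty subgraph has a vertex of degree less than $2d$.

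*Proof.* Read up to $\lceil2nd\rceil$ edges. In the graph they form, repeatedly delete vertices of degree less than $2d$. If anything remains, it has minimum degree at least $d+1$. A radius-$k$ BFS there finds a cycle, since otherwise it reaches more than $d^k=n$ vertices. If nothing remains, fewer than $2nd$ edges were read. We then read the whole graph, and the deletion order is the certificate. ∎

We always apply Lemma 4 first.

## 3. Deterministic ball growing

In this section $k$ and $\alpha$ need not be constants.

**Lemma 5.** Let $2\le\alpha\le k$, $t=\alpha/\gcd(\alpha,k)$, and $1\le L\le d^{1/k}$. Given a vertex set $S$, one can find a $C_{\le2k}$ or delete a superset of $S$ without destroying any $C_{\le2\alpha}$. The algorithm is deterministic and takes time
$$O\big(t\,nd^\alpha/L+|S|\,d^\alpha L^{k-1}\big).$$

*Proof.* Put $\rho=d^\alpha/L$. Let $\beta(i)=\max_v|B(v,i)|$ in the current graph. Deletions do not increase $\beta$, and $\beta(i+i')\le\beta(i)\beta(i')$. All searches below have radius at most $k$. If one finds a cycle, we stop, and that search costs $O(n)$.

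*One round.* Suppose we know that $\beta(\tau)\le b$, where $\tau=s+\ell\alpha\le k$, $1\le s\le\alpha$ and $\ell\ge0$. Put $\theta=b/\rho^\ell$. To process a surviving vertex $v$, grow a truncated BFS from it.

- If $|B(v,s)|\le\theta$, call $v$ *light* and stop the search. This costs $O(\theta)$.
- Otherwise, continue to the first $i\in\{0,\dots,\ell-1\}$ with
$$|B(v,s+(i+1)\alpha)|\le\rho\,|B(v,s+i\alpha)|.$$
Such an $i$ exists, since otherwise $|B(v,\tau)|>b$. Delete $B(v,s+i\alpha)$. This destroys no $C_{\le2\alpha}$ and costs $O(\rho)$ per deleted vertex.

If all vertices are processed, then afterwards $\beta(s)\le\theta$.

*The schedule.* For $1\le i\le t$, write $ik=s_i+e_i\alpha$ with $1\le s_i\le\alpha$. Then $0\le e_i\le k-1$. Also $s_i<\alpha$ for $i<t$, and $s_t=\alpha$. Round $i$ has $s=s_i$ and threshold $\theta_i=d^{s_i}L^{e_i}$, obtained as follows.

Round 1 uses $\tau=k$ and $b=n$, so its threshold is $d^k/\rho^{e_1}=\theta_1$.

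Round $i\ge2$ uses $\tau=s_{i-1}+s_1$ and $b=\theta_{i-1}\theta_1$. Here $s_1<\alpha\le k$, so $k\ge s_1+\alpha\ge\tau$. We have $\tau=s_i+\ell\alpha$ with $\ell=e_i-e_{i-1}-e_1\in\{0,1\}$, and hence $b/\rho^\ell=\theta_i$.

In rounds $i<t$, process all vertices. Since $\theta_i\le d^{\alpha-1}L^{k-1}\le\rho$, each round costs $O(n\rho)$. In round $t$, process only the surviving vertices of $S$, and delete the light ones too. This is safe because their radius-$\alpha$ searches found no cycle. The last round costs $O(n\rho+|S|d^\alpha L^{k-1})$. ∎

With $L=1$ and $S=V$, Lemma 5 finds a $C_{\le2k}$ or certifies $g>2\alpha$, in time $O(t\,n^{1+\alpha/k})$.

**Proof of Theorem 3.** We first replace the factor $t$ by $O(\log n)$. Put $\lambda=\log_2n$.

If $k\le\alpha(1+2/\lambda)$, run the procedure with $k$ replaced by $\alpha$. This costs $O(n^2)=O(n^{1+\alpha/k})$.

Otherwise, round $\alpha$ up to $\alpha'$ and $k$ down to $k'$, both multiples of $\lceil\alpha/\lambda\rceil$. Each changes by at most $\alpha/\lambda$. Therefore
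$$\alpha'\le k',\qquad \frac{\alpha'}{k'}\le\frac\alpha k+O(1/\lambda),\qquad \frac{\alpha'}{\gcd(\alpha',k')}\le\lceil\lambda\rceil.$$
Run the procedure with $(\alpha',k')$. In both cases we find a $C_{\le2k}$ or certify $g>2\alpha$ in time $O(n^{1+\alpha/k}\log n)$.

Now binary search over $\alpha$, using $k=\lceil\gamma\alpha\rceil$. Maintain a value $\alpha_0$ with $g>2\alpha_0$, and a larger value $\alpha_1$ at which a cycle was returned. Initially they are $1$ and $n$. After $O(\log n)$ calls, $\alpha_1=\alpha_0+1\le\lceil g/2\rceil$. Return the cycle found at $\alpha_1$. ∎

## 4. An embedding that separates consecutive BFS levels

From now on, $2\le\alpha\le k$ are constants, and
$$j=k-\alpha+1.$$

**Lemma 6.** Let $G$ be a nonempty graph with at most $n$ vertices and minimum degree at least an integer $D\ge1$. For an integer $J\ge1$, put
$$R=2n\,(4/D)^kJ^{\alpha-1}.\tag{2}$$
There are vectors $\psi_x$, one per vertex, and a unit vector $u$ with the following properties.

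1. $\langle\psi_x,u\rangle=1$ for every $x$.
2. If $x$ is tree-like, then $\|\psi_x\|^2\le R$.
3. If $a$ is tree-like, $f$ is supported on $V_{\alpha-1}(a)$, and $W=\sum_xf_x\psi_x$, then
$$\sum_{b\in V_\alpha(a)}\langle W,\psi_b\rangle^2=O\!\left(\frac{n^2\|f\|^2}{J\,D^{2j-1}}\right).$$
4. Given a matrix $\Pi$ with $r$ rows, all vectors $\Pi\psi_x$ can be computed in $O(nDJr)$ operations.

*Proof.* Let each vertex select $D$ incident edges, and let $H$ be the union of the selected edges. Its degrees $\kappa_x$ satisfy $\kappa_x\ge D$ and $M:=\sum_x\kappa_x\le2nD$. In particular, $M/\kappa_x\le2n$.

Let $A_{xy}=(\kappa_x\kappa_y)^{-1/2}$ for edges $xy$ of $H$, and $A_{xy}=0$ otherwise. The matrix $A$ is symmetric, has spectrum in $[-1,1]$, and fixes the unit vector $u$ given by $u_x=\sqrt{\kappa_x/M}$.

We claim that if $a$ is tree-like in $G$ and $z$ is supported on $B(a,i)$, where $0\le i\le k$, then
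$$\|A^{k-i}z\|\le(2/\sqrt D)^{k-i}\|z\|.\tag{3}$$
All walks involved stay in $B(a,k)$, so we may replace $A$ by its principal submatrix on that tree. Write this submatrix as $U+U^{\mathsf T}$, where $U$ contains the (child, parent) entries. The columns of $U$ have disjoint supports. Column $y$ has squared norm at most $\kappa_y\cdot\frac1{D\kappa_y}=1/D$. Thus $\|U\|\le D^{-1/2}$, which proves (3).

Define
$$y(\lambda)=1-(1-\lambda^2)^J,\qquad F(\lambda)=\lambda^jy(\lambda)^\alpha,\qquad \psi_x=\sqrt{M/\kappa_x}\;F(A)\mathbf e_x.$$

*Property 1* follows from $F(1)=1$.

*Property 2.* On $[-1,1]$ we have $0\le y(\lambda)\le\min(1,J\lambda^2)$. Hence
$$F(\lambda)^2\le\lambda^{2j}(J\lambda^2)^{\alpha-1}=J^{\alpha-1}\lambda^{2k}.$$
By (3), $\|\psi_x\|^2\le2nJ^{\alpha-1}\|A^k\mathbf e_x\|^2\le R$.

*Property 3.* Write $F(\lambda)^2=\lambda^{2j}-\lambda^{2j-1}\eta(\lambda)$, where $\eta(\lambda)=\lambda(1-y(\lambda)^{2\alpha})$. On $[-1,1]$,
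$$|\eta(\lambda)|\le2\alpha|\lambda|e^{-J\lambda^2}\le\alpha/\sqrt J.$$
Let $s$ be a unit vector supported on $V_\alpha(a)$. Obtain $f',s'$ from $f,s$ by multiplying coordinate $x$ by $\sqrt{M/\kappa_x}$. Then
$$\sum_bs_b\langle W,\psi_b\rangle=\langle f',A^{2j}s'\rangle-\langle A^jf',\,\eta(A)A^{j-1}s'\rangle.$$

The first term is zero. Otherwise, $G$ has a closed walk through $a$ of length
$$(\alpha-1)+2j+\alpha=2k+1.$$
Such a walk stays in $B(a,k)$, but a tree has no odd closed walk.

For the second term, apply (3) to $f'$ with $i=\alpha-1$ and to $s'$ with $i=\alpha$. Its absolute value is at most
$$2n\cdot\frac{\alpha}{\sqrt J}\cdot(2/\sqrt D)^{2j-1}\|f\|.$$
Maximizing over $s$ and squaring proves the property.

*Property 4.* Applying $F(A)$ to a row of $\Pi$ takes $O(J)$ multiplications by $A$, each costing $O(nD)$. ∎

**Precision.** All our parameters are polynomially bounded. The operators $A$, $I-A^2$ and $y(A)$ have norm at most 1, so rounding errors accumulate only additively. Fixed-point numbers with $O(\log n)$ bits therefore give error $n^{-C}$ for any desired $C$. The estimates below have enough slack to absorb this error, and we suppress it. Fast matrix products are computed exactly on the rounded, rescaled integers.

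## 5. Reporting large inner products

**Lemma 7.** Let $p,q\le n^{O(1)}$, $1\le h\le q$ and $r\le h^{0.32}$. We are given at most $p$ vectors $w_a$ and at most $q$ vectors $\varphi_b$ in $\mathbb R^r$, with $O(\log n)$-bit fixed-point entries. Put $\mu_a=\sum_b\langle w_a,\varphi_b\rangle^2$. Whp we can:

1. compute estimates $\hat\mu_a\in[\mu_a,2\mu_a]$ in time $\tilde O((p+q)r)$;
2. output a list containing every pair with $|\langle w_a,\varphi_b\rangle|\ge1/2$, in time $n^{o(1)}\big((p+q)h+\sum_a\mu_a\big)$.

*Proof.* For part 1, apply (JL) with $\epsilon=1/3$ to the vectors $z_a=(\langle w_a,\varphi_b\rangle)_b$, and take $\hat\mu_a=\frac32\|\Pi z_a\|^2$. Each coordinate of $\Pi z_a$ is the inner product of $w_a$ with a linear combination of the $\varphi_b$ that does not depend on $a$. This gives the time bound.

For part 2, if $\hat\mu_a\ge q$, output all pairs involving $a$, at cost $O(\mu_a)$. Group the other indices $a$ by the least power of two $\beta\ge\max(h,\hat\mu_a)$. Then $\mu_a\le\beta\le2q$ and $\beta=O(h+\mu_a)$.

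Consider one group, of size $p_\beta$. Hash the indices $b$ independently into $\lceil C\beta\log n\rceil$ buckets, and give them independent random signs. For each bucket and each bit position of the index, split the bucket in two according to that bit. Form the signed sum of the $\varphi_b$ in each half.

Compute the inner products of all these sums with every $w_a$ in the group. For each $a$ and each bucket, decode an index by choosing, at each bit position, the half with the larger absolute inner product. Output the resulting pair if the index is valid.

Fix $(a,b)$ with $|\langle w_a,\varphi_b\rangle|\ge1/2$. In any half of $b$'s bucket, the total contribution of the other indices has second moment at most $\mu_a/(C\beta\log n)\le1/(C\log n)$. For large $C$, Chebyshev's inequality and a union bound show that, with probability at least $1/2$, all $O(\log n)$ such contributions have absolute value below $1/4$. In that event $b$ is decoded. Repeating $O(\log n)$ times finds all required pairs whp.

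Forming the sums costs $\tilde O(qr)$. Their products with the $w_a$ split into $h\times r\times h$ blocks, so by (MM) they cost $n^{o(1)}(p_\beta+h)\beta$. Summing over the $O(\log n)$ groups gives the bound. ∎

## 6. The screening procedure

Let $G$ be a nonempty graph with at most $n$ vertices, $O(nd)$ edges, and minimum degree at least an integer $D$, where $1\le D\le2d$. For each vertex $v$, suppose we are given sets
$$X_v,P_v\subseteq V_{\alpha-1}(v),\qquad Q_v\subseteq V_1(v),$$
with $|X_v|\le\xi$, $|P_v|\le p$ and $|Q_v|\le q$.

A *witness* is a triple $(a,c,b)$ with $a\in P_c$ and $b\in Q_c\cap X_a$. In a witness, $b$ and $c$ are adjacent vertices of $V_{\alpha-1}(a)$. Hence $a$ is not tree-like, and BFS from $a$ finds a $C_{\le2k+1}$.

For a per-vertex time budget $T\ge d$, define
$$h=\frac Tp,\qquad J=\left\lceil\frac{n^2q}{D^{2j-1}T^2}\right\rceil,\qquad Z=\frac{Rq}{h},\tag{4}$$
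with $R$ as in (2). All parameters are assumed to be $n^{O(1)}$.

**Proposition 8.** Suppose that $n^{\Omega(1)}\le h\le q\le p$, that $D\le p$, and that
$$Z=O(h^{6/19}),\qquad \xi Z^3=O(T).\tag{5}$$
Then whp, in time $n^{1+o(1)}T$, we can either find a $C_{\le2k+1}$ or compute sets $S_a\subseteq X_a$ of size at most $T/q$ such that every witness $(a,c,b)$ has $b\in S_a$.

*Proof.* Note that $1\le J\le R\le Z$ and $Z^3=O(h)$.

**Step 1: project and bound the norms.** Take the vectors of Lemma 6. Apply (JL) with $\epsilon_1=1/(200R)$ to obtain vectors $\chi_x=\Pi_1\psi_x$ of dimension $\tilde O(R^2)$. This costs $\tilde O(nDJR^2)=\tilde O(nph)=\tilde O(nT)$.

Test whether a vertex maximizing $\|\chi_x\|$ is tree-like. If it is not, return the resulting cycle. Otherwise, Lemma 6(2) and (JL) give, for all $x,y$,
$$\|\chi_x\|^2\le2R,\qquad\|\psi_x\|^2\le2R,\qquad|\langle\chi_x,\chi_y\rangle-\langle\psi_x,\psi_y\rangle|\le\tfrac1{100}.\tag{6}$$

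**Step 2: find a functional for each vertex $a$.** Start with the zero vector $f$ on $X_a$. At any time, write
$$v=\sum_xf_x\chi_x,\qquad W=\sum_xf_x\psi_x,\qquad\sigma=\sum_xf_x,$$
$$S=\{x\in X_a:\langle v,\chi_x\rangle<1\}.$$
While $|S|>T/q$, add $1/(R|S|)$ to $f_x$ for every $x\in S$, and recompute $v$ and $S$. The vector $W$ is used only in the analysis.

Each update increases $\sigma$ by $1/R$. It adds to $v$ the mean of $\{\chi_x:x\in S\}$ divided by $R$. So it increases $\|v\|^2$ by at most $2/R+2R/R^2=4/R$. Thus $\|v\|^2\le4\sigma$ always. By Lemma 6(1) and (6),
$$\sigma^2=\langle W,u\rangle^2\le\|W\|^2\le4\sigma+\sigma^2/100.$$
Hence $\sigma<5$, and the loop ends within $5R$ updates. Each update raises a coordinate of $f$ by at most $q/(RT)$, so $\|f\|_\infty\le5q/T$.

Call the final values $f_a,W_a,S_a$. They satisfy
$$\|W_a\|\le5,\qquad\|f_a\|^2\le25q/T,\qquad\langle W_a,\psi_b\rangle\ge0.95\quad(b\in X_a\setminus S_a).\tag{7}$$
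The last inequality uses (6) and $\sigma<5$. The total cost is $\tilde O(n\xi R^3)=\tilde O(nT)$.

**Step 3: project again.** The vectors $W_a$ depend on $\Pi_1$, so we draw a fresh projection $\Pi_2$, with $\epsilon_2=1/(30\sqrt Z)$. Its dimension $r=O(Z\log n)$ is at most $h^{0.32}$ for large $n$, because $6/19<0.32$. Compute
$$\varphi_b=\Pi_2\psi_b,\qquad w_a=\Pi_2W_a=\sum_x(f_a)_x\varphi_x.$$
This costs $O(nDJr+n\xi r)=\tilde O(nT)$. By (JL), (6) and (7), for all $a,b$,
$$|\langle w_a,\varphi_b\rangle-\langle W_a,\psi_b\rangle|\le5\epsilon_2\sqrt{2R}\le\tfrac14\sqrt{h/q}.\tag{8}$$
In particular,
$$\langle w_a,\varphi_b\rangle\ge0.7\qquad(b\in X_a\setminus S_a).\tag{9}$$

**Step 4: bound the sum of squared inner products.** Put
$$I_a=\{c:a\in P_c\},\qquad\mu(a)=\sum_{c\in I_a}\sum_{b\in Q_c}\langle w_a,\varphi_b\rangle^2.$$
Suppose $a$ is tree-like, and root the tree on $B(a,k)$ at $a$. Each $c\in I_a$ has depth $\alpha-1<k$, so $Q_c$ consists of children of $c$ and possibly its parent. The children of distinct vertices $c$ form disjoint subsets of $V_\alpha(a)$. By Lemma 6(3), (7) and the choice of $J$,
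$$\sum_{b\in V_\alpha(a)}\langle W_a,\psi_b\rangle^2=O\!\left(\frac{n^2q}{JD^{2j-1}T}\right)=O(T).$$
Each of the at most $|I_a|$ parent terms satisfies $\langle W_a,\psi_b\rangle^2\le50R=O(h)$. The squared errors in (8) sum to at most $|I_a|h/16$. Therefore
$$\mu(a)=O(T+h|I_a|)\qquad\text{for every tree-like }a.\tag{10}$$

For each $c$, apply Lemma 7(1) to $\{w_a:a\in P_c\}$ and $\{\varphi_b:b\in Q_c\}$. Adding the results estimates every $\mu(a)$ within a factor of 2, in total time $\tilde O(nT)$.

Test whether a vertex maximizing the estimated ratio $\mu(a)/(T+h|I_a|)$ is tree-like. If it is not, return the resulting cycle. Otherwise, the bound in (10) holds for *every* vertex, with its constant doubled. Since $\sum_a|I_a|\le np$, we get
$$\sum_a\mu(a)=O(nT).$$

**Step 5: report.** For each $c$, apply Lemma 7(2) to the same two families. The total time is
$$n^{o(1)}\Big(n(p+q)h+\sum_a\mu(a)\Big)=n^{1+o(1)}T.$$
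For each reported triple $(a,c,b)$, test whether $b\in X_a$. If so, it is a witness, and we return a cycle. By (9), every witness with $b\notin S_a$ is reported. So if no witness is found, the sets $S_a$ have the required property. ∎

## 7. Proofs of the main theorems

For Theorem 2, put $L=n^\delta$ and $T=d^\alpha/L$. We must achieve time $n^{1+o(1)}T$. We stop whenever a subroutine returns a cycle.

### Theorem 2 for $\alpha=2$

Here $d=L^{19k/4+1}$, and the graph contains a triangle.

Order the vertices by repeatedly removing one of minimum degree. Let $N^+(v)$ be the set of later neighbors of $v$. By Lemma 4, $|N^+(v)|<2d$.

For each power of two $D$, let $G_D$ be the graph remaining when the minimum degree first becomes at least $D$. It is empty if this never happens, in particular when $D\ge2d$. Every vertex outside $G_{2D}$ has fewer than $2D$ later neighbors.

Let $c,a,b$ be the vertices of a triangle, listed in this order. For some $D<2d$, the vertex $c$ lies in $G_D\setminus G_{2D}$, and then the whole triangle lies in $G_D$. We try all $O(\log n)$ values of $D$ with $G_D$ nonempty.

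If $D\le\sqrt T$, test all pairs in $N^+(v)$ for adjacency, for every $v\in G_D\setminus G_{2D}$. This costs $\tilde O(nT)$.

If $D>\sqrt T$, apply Proposition 8 to $G_D$ with
$$X_v=N^+(v),\qquad P_v=Q_v=\begin{cases}N^+(v)&v\notin G_{2D},\\ \emptyset&v\in G_{2D}.\end{cases}$$
Take $\xi=2d$ and $p=q=2D$. Then $h=T/(2D)$ satisfies $\frac14L^{19k/4}\le h\le q$.

To check (5), put $Y=n/(D^{k-2}T)$. Since $\sqrt T<D<2d$, we have $Y=\Omega(1)$ and $Y\le n/T^{k/2}=L^{k/2}$. As $j=k-1$, equations (2) and (4) give
$$J=\lceil2Y^2\rceil=O(Y^2),\qquad Z=O\!\left(\frac{nY^2}{D^k}\cdot\frac{D^2}{T}\right)=O(Y^3)=O(L^{3k/2}).$$
Thus $Z=O(h^{6/19})$. Also $\xi Z^3=O(dL^{9k/2})=O(T)$, because $T=dL^{19k/4}$.

If the proposition returns sets, test whether $bc$ is an edge for every $c$, every $a\in P_c$ and every $b\in S_a$. There are at most $np\cdot T/q=nT$ tests, and any success gives a triangle. For the correct $D$, our triangle gives a witness $(a,c,b)$, so some test succeeds. ∎

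### Theorem 2 for $\alpha\ge3$

Here $d=L^{7\alpha^2k^2}$.

First run Lemma 5 on a copy of the graph, with $\alpha-1$ in place of $\alpha$, with $1$ in place of $L$, and with $S=V$. This costs $O(nd^{\alpha-1})=O(nT)$. If it finds no cycle, then $g=2\alpha-1$.

Put
$$\Delta=dL^k,\qquad\nu=k(\alpha-1)+1,\qquad D=\lceil d/L^\nu\rceil.$$
At most $4n/L^k$ vertices have degree above $\Delta$. Delete them using Lemma 5, now with parameters $\alpha$ and $L$. This costs $O(nT)$.

Next, while some vertex has degree below $D$, run a truncated BFS of radius $\alpha$ from it and delete it. Each search costs $O(D\Delta^{\alpha-1})=O(T)$.

If no cycle has been found, every shortest cycle survives, and all remaining degrees lie in $[D,\Delta]$. Apply Proposition 8 with
$$X_v=P_v=V_{\alpha-1}(v),\qquad Q_v=V_1(v),\qquad\xi=p=\Delta^{\alpha-1},\qquad q=\Delta.$$
These sets take $O(np)=O(nT)$ time to compute. We have $h=T/p=d/L^\nu$, so $h\le D\le q\le p$.

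To check (5), use $2j-1+2\alpha=2k+1$, $j\le k-1$ and $k+2\le2\nu$. They give
$$J=O\big(L^{k+2+\nu(2j-1)}\big)=O(L^{2k\nu}),\qquad R=O\big(L^{k\nu+2k\nu(\alpha-1)}\big).$$
Also $q/h=L^{k+\nu}\le L^{k\nu}$ and $\nu\le\alpha k$. Therefore
$$Z=O(L^{2\alpha k\nu})=O(L^{2\alpha^2k^2}),\qquad h=L^{7\alpha^2k^2-\nu}\ge L^{6.5\alpha^2k^2}.$$
Since $6.5\cdot\frac6{19}>2$, we get $Z=O(h^{6/19})$. It follows that $\xi Z^3=O(ph)=O(T)$.

Take a vertex $a$ on a shortest cycle, and let $cb$ be the opposite edge. Distances along a shortest cycle equal distances in the graph, so $b,c\in V_{\alpha-1}(a)$. Thus $(a,c,b)$ is a witness.

If the proposition returns sets, then for every $a$ and every $b\in S_a$, scan the neighbors of $b$ for a member of $X_a$. This costs $\tilde O(n(T/q)\Delta)=\tilde O(nT)$. It finds a witness, and hence a $C_{\le2k+1}$. ∎

### Theorem 1

Run Theorem 2 with $\alpha=2$, stopping at its time bound. Also run Theorem 3 with $\gamma=(3k+1)/6$. Return the shortest cycle found. The second call is within the claimed time, since
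$$\frac1\gamma=\frac2k-\frac{2}{k(3k+1)}<\frac2k-\frac4{k(19k+4)}.$$

If $g=3$, the first call whp returns a cycle of length at most $2k+1$.

If $g=4$, the second call returns one of length at most $2k+2\le\frac43(2k+1)$.

If $g\ge5$, put $s=\lceil g/2\rceil\ge3$. The second call returns a cycle of length at most
$$2\lceil\gamma s\rceil\le\frac{(3k+1)s+5}{3}.$$
This is at most $(2k+1)(2s-1)/3\le(2k+1)g/3$ whenever $(k+1)s\ge2k+6$. The only remaining case is $(k,s)=(2,3)$, where the length is at most $2\lceil7/2\rceil=8\le5g/3$. ∎
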